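\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The sharp range in the Mockenhaupt-Mitsis-Bak-Seeger theorem]{The sharp $L^q\to L^p$ range in the Mockenhaupt-Mitsis-Bak-Seeger Fourier restriction theorem}
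\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider measures on $\RR^d$ with Frostman exponent $a$ and Fourier decay exponent $b/2$. For $0<b\le a<d$, we find all pairs $(q,p)$, endpoints included, for which these hypotheses imply an $L^q\to L^p$ extension estimate. A single measure, supported on a set of dimension $a$, fails every other estimate. For $b>a$, we find the range up to its boundary when the fractional part of $d/b$ exceeds $1/4$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Result}
We ask which Fourier extension estimates follow from the two hypotheses of the next theorem. Throughout, $1\le p<\infty$ and $1\le q\le\infty$.

\begin{theorem}[Mockenhaupt \cite{Moc}, Mitsis \cite{Mit}, Bak-Seeger \cite{BS}]\label{MMBS}
Let $0<a,b<d$, and put $\kappa=(d-a)/b$ and $p_*=2+4\kappa$. Let $\mu$ be a Borel measure on $\RR^d$ such that
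\begin{enumerate}
\item[(A)] $\mu(B(x,r))\lesssim r^a$ for all $x\in\RR^d$ and $r>0$;
\item[(B)] $|\wh\mu(\xi)|\lesssim(1+|\xi|)^{-b/2}$ for all $\xi\in\RR^d$.
\end{enumerate}
If $q=2$ and $p\ge p_*$, then
\begin{enumerate}
\item[(R)] $\|\wh{f\mu}\|_{L^p(\RR^d)}\lesssim\|f\|_{L^q(\mu)}$ for all $f\in L^q(\mu)$.
\end{enumerate}
\end{theorem}

Since (B) implies (A) with exponent $b/2$ \cite{Mit}, nothing is lost by assuming $b\le 2a$. Interpolation and H\"older's inequality extend (R) to all pairs with $p/q'\ge1+2\kappa$ and $p\ge p_*$. Fraser, Hambrook, and Ryou \cite{FHR} proved in every dimension that the first condition is necessary. This settles the case $q\le2$. It leaves undecided the triangle $p/q'\ge 1+2\kappa$, $p<p_*$, where the restriction conjecture for the sphere lies.

We decide this triangle. The answer involves the function
\[
P(x)=2+2x+2\dist(x,\ZZ),\qquad x\ge0.
\]
For each integer $m\ge0$, $P$ has slope $4$ on $[m,m+\frac12]$ and equals $2m+4$ on $[m+\frac12,m+1]$.

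\begin{theorem}[Main Theorem]\label{main}
Let $0<b\le a<d$. The estimate (R) holds for every measure satisfying (A) and (B) if and only if
\begin{equation}\label{range}
\frac{p}{q'}\ge1+2\kappa
\qquad\text{and}\qquad
\begin{cases}p\ge P(\kappa)&\text{if }\kappa\notin\NN,\\ p>P(\kappa)&\text{if }\kappa\in\NN.\end{cases}
\end{equation}
Moreover, there is one probability measure, satisfying (A) and (B) and supported on a compact set of Hausdorff dimension $a$, for which (R) fails at every pair outside \eqref{range}.
\end{theorem}

The proof occupies Sections \ref{sec:weighted} to \ref{sec:measure}.

\begin{remark}
If $\kappa\le1/2$, then $P(\kappa)=p_*$. In this case Theorem \ref{MMBS} cannot be improved even for bounded $f$. If $\kappa>1/2$, then $P(\kappa)<p_*$, and we obtain estimates below the exponent $p_*$ with no additional hypothesis. For instance, if $d=2$ and $a=b=1$, then \eqref{range} reads $p\ge3q'$, $p>4$. Thus the sharp restriction theorem for the circle \cite{Zyg} is a consequence of (A) and (B) alone.
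\end{remark}

\subsection{Salem Sets and the Case \texorpdfstring{$b>a$}{b>a}}
When $a=b$, condition (B) gives $\wh\mu\in L^p$ for $p>2d/a$. The natural analogue of the restriction conjecture would assert the same for $\wh{f\mu}$ with $f$ bounded. By Theorem \ref{main}, this analogue is true exactly when $d/a$ is an integer.

\begin{corollary}
Let $0<a=b<d$. Every measure satisfying (A) and (B) satisfies (R) with $q=\infty$ for
\[
p>\frac{2d}{a}+\dist\Big(\frac{2d}{a},2\ZZ\Big).
\]
Some such measure, supported on a Salem set of dimension $a$, fails (R) for all $q$ whenever $p$ is smaller than the right side.
\end{corollary}

When $b>a$, a third necessary condition appears. Put $\kappa_0=(d-b)/b$, and write $\{\cdot\}$ for the fractional part. Define
\[
\kappa_1=\begin{cases}\min(\kappa,\lfloor\kappa_0\rfloor+\frac12)&\text{if }\{\kappa_0\}<\frac12,\\ \kappa&\text{if }\{\kappa_0\}\ge\frac12,\end{cases}
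\qquad
\Gamma=\frac{2a-b}{4b(\kappa_1-\kappa_0)}.
\]
If $a<b\le2a$, then $\kappa_0<\kappa_1\le\kappa\le\kappa_0+\frac12$ and $P(\kappa_1)=P(\kappa)$.

\begin{theorem}\label{nongeo}
Let $0<a<b\le2a$ and $b<d$.
\begin{enumerate}[(i)]
\item Conditions (A), (B), and \eqref{range} imply (R).
\item There is a probability measure, satisfying (A) and (B) and supported on a compact Salem set of dimension $b$, for which (R) fails unless
\begin{equation}\label{range2}
p\ge P(\kappa_0)\qquad\text{and}\qquad \frac p{q'}\ge1+2\kappa+\Gamma\,(P(\kappa)-p)_+ .
\end{equation}
\item If $\{d/b\}>1/4$ and both inequalities in \eqref{range2} are strict, then (A) and (B) imply (R).
\end{enumerate}
\end{theorem}

Theorem \ref{nongeo} is not a complete answer. We do not know whether (iii) holds when $\{d/b\}\le1/4$, and we leave part of the boundary of \eqref{range2} undecided. Both gaps lie in the strip $P(\kappa_0)\le p\le P(\kappa)$.

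\subsection{Notation}
We write $e(t)=e^{2\pi it}$ and $\wh\mu(\xi)=\int e(-x\cdot\xi)\,d\mu(x)$. For $\ZZ^d$-periodic functions, the hat denotes Fourier coefficients. Balls $B(x,r)$ are closed, $q'$ is the exponent conjugate to $q$, and $\EE$ denotes an average over a finite set. A density is identified with the measure it defines.

We let $[\mu]$ be the least constant for which (A) and (B) both hold. We let $\cN_{q,p}(\mu)\in[0,\infty]$ be the least constant in (R). The notation $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The constant $C$ may depend on $a,b,d$ and on Lebesgue exponents. Any further dependence is stated.

\subsection{Organization of the Paper}
Section \ref{sec:motivation} reviews earlier work and the ideas of the proof. Section \ref{sec:weighted} proves weighted $L^2$ estimates, and Section \ref{sec:positive} deduces the positive results from them. Section \ref{sec:finite} sets up a finite model. Section \ref{sec:failure} uses this model to build smooth counterexamples. Section \ref{sec:measure} combines them into one singular measure and completes the proofs. Section \ref{sec:glossary} lists the fixed notation.

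\section{Motivation and Discussion}\label{sec:motivation}

\subsection{Previous Work}
Hambrook and {\L}aba \cite{HL13} first showed that $p_*$ is optimal for $q=2$ on the line. Their result was extended in \cite{Chen16,HL16}. The full range of $a$ and $b$ was reached for $d=1$ by Fraser, Hambrook, and Ryou \cite{FHR1} and by Li and Liu \cite{LL}, and for all $d$ in \cite{FHR}. These are Knapp-type examples, built from arithmetic progressions or lattices, and the obstruction they give is $p/q'\ge1+2\kappa$. The measures of \cite{FHR} satisfy (A) and (B) with an arbitrarily small loss in the exponents. Ours have no loss.

Estimates with $p<p_*$ are known for particular measures \cite{CS,LW,SS,Li}. They are also known under additional hypotheses on convolution powers \cite{Chen14}, the Fourier spectrum \cite{CFO1}, or the $L^q$-dimensions \cite{CFO2}. For the sphere in dimension $d\ge3$, such estimates go back to Bourgain \cite{Bou}. There $\kappa=1/(d-1)\le1/2$, so Theorem \ref{main} shows that none of them follows from (A) and (B). To our knowledge, the range implied by (A) and (B) for $q>2$ had not been determined.

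\subsection{Key Ideas of the Proof}
For even $p$, the Hardy-Littlewood majorant property gives $\|\wh{f\mu}\|_p\le\|f\|_\infty\|\wh\mu\|_p$. Mockenhaupt \cite{MocH} related this property to the restriction problem. For its failure at other exponents, see \cite{GR,MS}. We use it to prove local $L^2$ estimates with the weight $|\wh{f\mu}|^{2j}$. We then run the endpoint argument of Bak and Seeger \cite{BS} with this weight in place of Lebesgue measure. For $b>a$ we also use the Hal\'asz-Montgomery large value method \cite{Mon}.

The counterexamples start from an observation of Mockenhaupt and Tao \cite{MT}: over a finite field, the cone in three dimensions has no extension estimate with $p<4$. We use the cone over a moment curve of any degree. Its frequencies are polynomials, and its Fourier transform is small because a polynomial has few roots. After twisting by the quadratic character, the Fourier transform is large at every square polynomial. Restricting the leading coefficient to an additive subgroup produces the sloped parts of $P$.

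We move these examples to $\RR^d$ digit by digit. Finite-field digit sets were used in a different way by Lai, Shi, and Xie \cite{LSX} to construct Salem measures. Our final limiting argument follows the Baire category constructions of K\"orner \cite{Kor} and Chen and Seeger \cite{CS}.

\section{Weighted Estimates}\label{sec:weighted}

In this section and the next, $\mu$ satisfies (A) and (B), and constants may depend on $[\mu]$. We write $Ef=\wh{f\mu}$ and $\|u\|_2=\|u\|_{L^2(\mu)}$. Let $\Phi_R(\xi)=\exp(1-|\xi/R|^2)$. Then $\Phi_R\ge1$ on $B(0,R)$ and $\wh{\Phi_R}>0$.

\subsection{Local Estimates}

\begin{lemma}\label{majorant}
\begin{enumerate}[(a)]
\item If $|f_i|\le g_i\in L^1(\mu)$ for $1\le i\le2k$, then for all $\xi_0$ and $R$,
\[
\Big|\int\Phi_R(\xi-\xi_0)\prod_{i=1}^kEf_i\,\overline{Ef_{k+i}}\,d\xi\Big|\le\int\Phi_R\prod_{i=1}^kEg_i\,\overline{Eg_{k+i}}\,d\xi .
\]
\item $\int\Phi_R|Eu|^2\lesssim R^{b\kappa}\|u\|_2^2$ for all $R\ge1$.
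\end{enumerate}
\end{lemma}

\begin{proof}
With $z=\sum_{i\le k}(x_i-x_{k+i})$, the integral on the left of (a) equals
\[
\int e(-\xi_0\cdot z)\,\wh{\Phi_R}(z)\prod_{i=1}^k f_i(x_i)\overline{f_{k+i}(x_{k+i})}\,d\mu(x_1)\cdots d\mu(x_{2k}).
\]
Taking absolute values inside gives (a). By (A), we have $\int\wh{\Phi_R}(x-y)\,d\mu(y)\lesssim R^{d-a}=R^{b\kappa}$. So (b) follows from the case $k=1$ of the formula and Schur's test.
\end{proof}

\begin{lemma}\label{local}
Let $|f|\le\one_S$ with $\mu(S)\le\theta$. Let $j\ge0$ be an integer, and let $B$ be any ball of radius $R\ge1$. Then
\[
\int_B|Eu|^2|Ef|^{2j}\lesssim\|u\|_2^2\cdot
\begin{cases}
R^{b(\kappa-j)}&\text{if }j<\kappa,\\
\theta^{2(j-\kappa)}&\text{if }j-\frac12<\kappa<j,\\
\theta^tR^{bt/2}&\text{if }j=\kappa\text{ and }0<t<1.
\end{cases}
\]
In the last case the constant depends on $t$.
\end{lemma}

\begin{proof}
The case $j=0$ follows from Lemma \ref{majorant}. Let $j\ge1$, $v=|u|$, and $\nu=\one_S\mu$. Two applications of Lemma \ref{majorant}(a) give
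\[
\int_B|Eu|^2|Ef|^{2j}\le X:=\int\Phi_R|Ev|^2|\wh\nu|^2|\wh\mu|^{2j-2}\le\int\Phi_R|Ev|^2|\wh\nu||\wh\mu|^{2j-1}.
\]
Since $|\wh\nu|\le\theta$, we have $|\wh\nu||\wh\mu|\le\frac12|\wh\nu|^2+|\wh\mu|\min(\theta,|\wh\mu|)$. As $X$ is finite, it follows that
\[
X\le2\int\Phi_R|Ev|^2|\wh\mu|^{2j-1}\min(\theta,|\wh\mu|).
\]
Split into the regions $\rho\le1+|\xi|<2\rho$, and apply (B) and Lemma \ref{majorant}(b). For some $c>0$,
\[
X\lesssim\|u\|_2^2\sum_{\rho=1,2,4,\dots}e^{-c\rho^2/R^2}\rho^{b(\kappa-j+1/2)}\min(\theta,\rho^{-b/2}).
\]
In the first case, bound the minimum by $\rho^{-b/2}$. In the third, bound it by $\theta^t\rho^{-b(1-t)/2}$. In the second, drop the exponential and sum two geometric series that meet at $\rho=\theta^{-2/b}$.
\end{proof}

\subsection{From Local to Global Estimates}
We use the following decomposition \cite[Lemma 5.1]{KT}. Let $m$ be a measure, $1\le s<\infty$, and $g\in L^s(m)$. Then there are disjoint sets $G_k$ and numbers $c_k\ge0$ with
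\begin{equation}\label{atoms}
g=\sum_{k\in\ZZ}c_kg_k,\quad|g_k|\le2^{-k/s}\one_{G_k},\quad m(G_k)\le2^k,\quad\sum_kc_k^s\lesssim\|g\|_{L^s(m)}^s.
\end{equation}
Indeed, take $G_k=\{g^*(2^k)<|g|\le g^*(2^{k-1})\}$, where $g^*$ is the decreasing rearrangement.

The next lemma is a weighted form of Theorem \ref{MMBS}. Its proof adapts that of \cite{BS}.

\begin{lemma}\label{weightedST}
Let $w\ge0$ be bounded and measurable, and let $\beta>0$. Suppose that $\int_B|Eu|^2w\le AR^\beta\|u\|_2^2$ for all $u$ and all balls $B$ of radius $R\ge1$. Then, with $r=2+4\beta/b$,
\[
\int|Eu|^rw\lesssim A\|u\|_2^r .
\]
\end{lemma}

\begin{proof}
Replacing $w$ by $w/A$, we may assume $A=1$. Put $E^*g(x)=\int g(\xi)e(x\cdot\xi)w(\xi)\,d\xi$. By duality, it suffices to show $\|E^*g\|_2\lesssim\|g\|_{L^{r'}(w)}$ for bounded $g$ with bounded support. Modulating $g$ translates $E^*g$. Hence any bound for $\|E^*g\|_2$ in terms of $|g|$ also holds for every translate of $\mu$.

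Fix a Schwartz function $\omega$ with $\wh\omega=1$ on $B(0,1)$. Fix an integrable $\zeta\ge|\omega|$ whose Fourier transform has compact support. For example, take a multiple of $(1+|x|)^{-d-1}*|\zeta_0|^2$, where $0\ne\wh{\zeta_0}\in C_c^\infty$. Put $\mu_R=\mu*R^d\zeta(R\,\cdot)$. We claim that
\begin{equation}\label{muR}
\|E^*g\|_{L^2(\mu_R)}^2\lesssim R^\beta\|g\|_{L^2(w)}^2\qquad(R\ge1).
\end{equation}
If $g$ is supported in a cube of side $R$, this is the dual of the hypothesis, averaged over translates of $\mu$. Since $\wh{\mu_R}$ is supported in $B(0,CR)$, cubes more than $CR$ apart make orthogonal contributions. This proves \eqref{muR}.

Now let $|g|\le\one_G$ and $|h|\le\one_H$, where $\int_Gw\le X^r$ and $\int_Hw\le Y^r$. By (B), $|\wh\mu(\xi)(1-\wh\omega(\xi/R))|\lesssim R^{-b/2}$. Therefore
\begin{equation}\label{split}
|\langle E^*g,E^*h\rangle_{L^2(\mu)}|\lesssim\|E^*g\|_{L^2(\mu_R)}\|E^*h\|_{L^2(\mu_R)}+R^{-b/2}X^rY^r .
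\end{equation}
If $R<1$, the last term alone bounds the left side. So the choices of $R$ below are legitimate even when $R<1$.

First take $h=g$ and $R^{b/4}=X$. Then \eqref{muR} and \eqref{split} give $\|E^*g\|_2\lesssim X^{r-1}$. Averaging over translates gives $\|E^*g\|_{L^2(\mu_R)}\lesssim X^{r-1}$ for every $R$.

Next suppose $X\le Y$. In \eqref{split}, use the last bound for $g$ and \eqref{muR} for $h$, with $R^{b/4}=X^{1/4}Y^{3/4}$. We obtain
\[
|\langle E^*g,E^*h\rangle_{L^2(\mu)}|\lesssim(XY)^{r-1}\big((X/Y)^{(r-2)/8}+(X/Y)^{1/2}\big).
\]
Finally, decompose a general $g$ by \eqref{atoms} with $s=r'$ and $m=w\,d\xi$. For some $\eta>0$,
\[
\|E^*g\|_2^2\lesssim\sum_{i,k}c_ic_k2^{-\eta|i-k|}\lesssim\sum_kc_k^2\lesssim\|g\|_{L^{r'}(w)}^2 .\qedhere
\]
\end{proof}

The last lemma of this section removes the assumption that $f$ is bounded.

\begin{lemma}\label{summation}
Let $r,j>0$ and $t\ge0$. Put $p=r+2j$ and $q=p/(t+r/2)$, and assume $2<q\le p$. Suppose that
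\begin{equation}\label{twofunction}
\int|Eu|^r|Ef|^{2j}\lesssim\theta^t\|u\|_2^r
\end{equation}
whenever $u\in L^2(\mu)$, $|f|\le\one_S$, and $\mu(S)\le\theta$. Then (R) holds.
\end{lemma}

\begin{proof}
Write $f=\sum c_kf_k$ as in \eqref{atoms}, with $s=q$ and $m=\mu$, and put $F_k=|Ef_k|$. By \eqref{twofunction},
\[
\int F_i^rF_k^{2j}\lesssim2^{(i-k)r(1/2-1/q)}.
\]
In particular, $\|F_k\|_p\lesssim1$. For $i\le k$, the function $\vartheta\mapsto\int F_i^{p\vartheta}F_k^{p(1-\vartheta)}$ is log-convex on $[0,1]$. It is bounded at both ends, and it decays exponentially in $k-i$ at $\vartheta=r/p$. Hence $\|F_iF_k\|_{p/2}\lesssim2^{-\eta|i-k|}$ for some $\eta>0$.

Fix an integer $n\ge p$. By H\"older's inequality, for some $\eta'>0$,
\begin{align*}
\int|Ef|^p\le\int\Big(\sum_k(c_kF_k)^{p/n}\Big)^n
&\lesssim\sum_{k_1,\dots,k_n}2^{-\eta'(\max k_i-\min k_i)}\prod_{i=1}^nc_{k_i}^{p/n}\\
&\lesssim\sum_kc_k^p .
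\end{align*}
Since $q\le p$, the last sum is $\lesssim\|f\|_{L^q(\mu)}^p$.
\end{proof}

\section{Proof of the Extension Estimates}\label{sec:positive}

\subsection{The Range \texorpdfstring{\eqref{range}}{(1.1)}}

\begin{prop}\label{positive}
For all $0<a,b<d$, conditions (A), (B), and \eqref{range} imply (R).
\end{prop}

\begin{proof}
Since $\mu$ is finite, we may assume $p/q'=1+2\kappa$. Interpolation with the $L^1\to L^\infty$ bound increases $p$ along this line. So it suffices to treat $p=P(\kappa)$ when $\kappa\notin\NN$, and $p$ slightly larger than $P(\kappa)$ when $\kappa\in\NN$. Write $\kappa=m+x$, where $m\ge0$ is an integer and $0<x\le1$.

Case 1: $x\le1/2$. Apply Lemma \ref{local} with $j=m$, and then Lemma \ref{weightedST} with $w=|Ef|^{2m}$ and $\beta=bx$. This gives \eqref{twofunction} with $r=2+4x$ and $t=0$. Thus $p=2m+2+4x=P(\kappa)$ and $p/q=1+2x$. If $m=0$, then $q=2$, and Lemma \ref{weightedST} with $w=1$ is already (R).

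Case 2: $1/2<x<1$. Apply Lemma \ref{local} with $j=m+1$ and let $R\to\infty$. This gives \eqref{twofunction} with $r=2$ and $t=2-2x$. Thus $p=2m+4=P(\kappa)$ and $p/q=3-2x$.

Case 3: $x=1$. Let $0<t<1$. Apply Lemma \ref{local} with $j=\kappa$, and then Lemma \ref{weightedST} with $w=|Ef|^{2j}$, $A\approx\theta^t$, and $\beta=bt/2$. This gives \eqref{twofunction} with $r=2+2t$. Thus $p=P(\kappa)+2t$ and $p/q=1+2t$.

In each case $p-p/q=1+2\kappa$. Apart from Case 1 with $m=0$, we also have $2<q\le p$, so Lemma \ref{summation} applies.
\end{proof}

\subsection{Further Estimates When \texorpdfstring{$b>a$}{b>a}}

\begin{lemma}\label{largevalues}
Let $d/b=k+x$, where $k\in\NN$ and $1/4<x<1/2$. If $|f|\le\one_S$ and $\mu(S)\le\theta$, then for all $\lambda>0$,
\[
|\{|Ef|>\lambda\}|\lesssim\lambda^{-2k-4x}\theta^{2x}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=bx=d-bk$, and fix $s$ with $b/2<s<2\alpha$. Let $W$ be a nonempty bounded measurable subset of $\{|Ef|>\lambda\}$. Among the covers of $W$ by dyadic cubes of side at least $1$, choose one that minimizes $M=\sum\side(I)^s$.

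\textit{Step 1: A bound for $M$.} There is a probability measure $\omega$ on $W$ with $\omega(I)\le\side(I)^s/M$ for all dyadic $I$ of side at least $1$. This is Frostman's construction. Place a unit mass at a point of $W$ in each unit cube meeting $W$. Working upward in scale, reduce the mass in $I$ proportionally whenever it exceeds $\side(I)^s$. The maximal cubes with equality cover $W$, so the total mass is at least $M$. Now normalize.

By Cauchy-Schwarz in $L^2(\mu)$ and (B),
\begin{align*}
\lambda^2\le\Big(\int|Ef|\,d\omega\Big)^2&\le\theta\iint|\wh\mu(\xi-\eta)|\,d\omega(\xi)\,d\omega(\eta)\\
&\lesssim\theta\sum_{\rho=1,2,4,\dots}\rho^{-b/2}\min(1,\rho^s/M)\lesssim\theta M^{-b/(2s)}.
\end{align*}

\textit{Step 2: Cubes of one size.} Let $\xi_1,\dots,\xi_L$ be the centers of the cubes of side $\rho$ in the cover. Then $L\le M\rho^{-s}$. By minimality, a ball of radius $T\rho$ with $T\ge1$ contains $\lesssim T^s$ of these centers. Since $bk<d$, (B) gives
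\[
m(\eta):=\int\Phi_\rho(\xi-\eta)|\wh\mu(\xi)|^{2k}d\xi\lesssim\rho^\alpha(1+|\eta|/\rho)^{-bk}.
\]
As $s<bk$, it follows that $\sum_{i,i'}m(\xi_i-\xi_{i'})\lesssim L\rho^\alpha$.

Let $\pi$ be the positive measure with $\wh\pi=|\wh\mu|^{2k}$. Then $|Ef|^{2k}$ is the Fourier transform of a complex measure dominated by $\pi$. By Cauchy-Schwarz,
\begin{align*}
\sum_i\int\Phi_\rho(\xi-\xi_i)|Ef|^{2k}d\xi&\le\int\Big|\sum_ie(-\xi_i\cdot z)\Big|\,\wh{\Phi_\rho}(z)\,d\pi(z)\\
&\le m(0)^{1/2}\Big(\sum_{i,i'}m(\xi_i-\xi_{i'})\Big)^{1/2}\lesssim M^{1/2}\rho^{\alpha-s/2}.
\end{align*}
Sum over dyadic $\rho\le M^{1/s}$, using $\alpha>s/2$. We get $\lambda^{2k}|W|\lesssim M^{\alpha/s}$. By Step 1, this is $\lesssim(\theta\lambda^{-2})^{2x}$.
\end{proof}

\begin{prop}\label{positive2}
Part (iii) of Theorem \ref{nongeo} holds.
\end{prop}

\begin{proof}
Put $p_0=P(\kappa_0)$, $p_1=P(\kappa)$, and $\gamma(p)=p-1-2\kappa-\Gamma(p_1-p)$. If $p_0=p_1$, Proposition \ref{positive} suffices. Otherwise $\kappa\notin\NN$, and that proposition handles $p\ge p_1$. So assume $p_0<p<p_1$ and $p/q<\gamma(p)$. We claim that, for $|f|\le\one_S$ and $\mu(S)\le\theta$,
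\begin{equation}\label{rwt}
|\{|Ef|>\lambda\}|\lesssim\lambda^{-p_i}\theta^{\gamma(p_i)},\qquad i=0,1.
\end{equation}
For $i=1$, this follows from Proposition \ref{positive}. For $i=0$, note that $(2a-b)/b=1-2(\kappa-\kappa_0)$.

Suppose $1/4<\{\kappa_0\}<1/2$. Then $p_1-p_0=4(\kappa_1-\kappa_0)$, so $\gamma(p_0)=2\{\kappa_0\}$. In this case \eqref{rwt} is Lemma \ref{largevalues}.

Suppose $\{\kappa_0\}\ge1/2$, and put $j=\lceil\kappa_0\rceil$. Since $p_0<p_1$, we have $j<\kappa<j+\frac12$. Hence $p_0=2j+2$, $p_1-p_0=4(\kappa-j)$, and $\gamma(p_0)=(j-\kappa_0)/(\kappa-\kappa_0)$. Let $\nu=\one_S\mu$. Lemma \ref{majorant} and (B) give $\int_{B(0,\rho)}|\wh\nu|^2\lesssim\min(\theta\rho^{b\kappa},\rho^{b\kappa_0})$ for $\rho\ge1$. Using Lemma \ref{majorant}(a) with $R\to\infty$, we get
\[
\int|Ef|^{2j+2}\le\int|\wh\nu|^2|\wh\mu|^{2j}\lesssim\sum_{\rho=1,2,4,\dots}\rho^{-bj}\min(\theta\rho^{b\kappa},\rho^{b\kappa_0})\lesssim\theta^{\gamma(p_0)}.
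\]
This proves \eqref{rwt}.

Since $\gamma$ is affine, integrating \eqref{rwt} in $\lambda$ gives $\int|Ef|^p\lesssim\theta^{\gamma(p)}$. This proves (R) for $q=\infty$. For $q<\infty$, \eqref{atoms} gives
\[
\|Ef\|_p\lesssim\sum_kc_k2^{-k/q}\min(2^k,1)^{\gamma(p)/p}\lesssim\|f\|_{L^q(\mu)}.\qedhere
\]
\end{proof}

\section{A Finite Model}\label{sec:finite}

In this section we construct functions on finite groups and move them to $\RR^d$.

\subsection{The Operator \texorpdfstring{$\cT$}{T}}
Let $\ell$ be an odd prime. Identify $V=\FF_\ell^d$ with $\{\zeta\in\ZZ^d:|\zeta|_\infty<\ell/2\}$. We call the components of $y=(y_1,\dots,y_n)\in V^n$ its digits. For a function $h$ on $V^n$, put $\wh h(\xi)=\EE_y\,h(y)e(-\xi\cdot y/\ell)$ and $\|\wh h\|_p^p=\sum_\xi|\wh h(\xi)|^p$. Let $h_j$ be the average of $h$ over the last $n-j$ digits.

The map $\iota(\xi)=\sum_j\ell^{j-1}\xi_j$ is a bijection from $V^n$ onto $\{\zeta\in\ZZ^d:|\zeta|_\infty<\ell^n/2\}$. Let $K\ge0$ be the Fej\'er kernel on $\RR^d/\ZZ^d$ with $\wh K(\zeta)=\prod_i(1-2|\zeta_i|/(\ell+1))_+$. Put $k(\xi)=\prod_j\wh K(\xi_j)$, and define
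\begin{equation}\label{T}
\cT h(x)=\EE_y\,h(y)\prod_{j=1}^nK(\ell^{j-1}x-y_j/\ell)=\sum_{\xi\in V^n}\wh h(\xi)k(\xi)e(\iota(\xi)\cdot x).
\end{equation}
The operator $\cT$ preserves nonnegativity, and $\cT1=1$.

\begin{lemma}\label{Tlemma}
Let $h\ge0$. The following hold with constants depending only on $d$.
\begin{enumerate}[(a)]
\item $\int_{B(x,\ell^{-j})}\cT h\lesssim\ell^{-jd}\|h_j\|_\infty$ for all $x$ and $0\le j\le n$.
\item $\cT h\ge c^nh(y)$ on the cube of side $\ell^{-n}$ centered at $\sum_j\ell^{-j}y_j$, where $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier coefficients of $\cT h$ and $\cT h_j$ agree on $|\zeta|_\infty<\ell^j/2$. So the two functions have the same convolution with the Fej\'er kernel whose spectrum is that cube. This convolution is at most $\|h_j\|_\infty$, and the kernel is $\gtrsim\ell^{jd}$ on $|x|_\infty\le\ell^{-j}/2$. This proves (a).

On the cube in (b), each point $\ell^{j-1}x-y_j/\ell$ is within $1/\ell$ of $\ZZ^d$ in the norm $|\cdot|_\infty$. There $K\gtrsim\ell^d$. Keeping one term of the average in \eqref{T} proves (b).
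\end{proof}

Fix a smooth $\phi\ge0$ that is supported in $[-1,1]^d$, positive on $[-\frac12,\frac12]^d$, and satisfies $\sum_{z\in\ZZ^d}\phi(x+z)=1$. Write $\phi_r=r^{-d}\phi(\cdot/r)$.

\begin{lemma}\label{transfer}
Let $|H|\le h$ on $V^n$. Suppose that
\begin{align}
\|h_j\|_\infty&\le C\ell^{j(d-a)}&&\text{for }0\le j\le n,\label{Ad}\\
|\wh h(\xi)|&\le C\ell^{-jb/2}&&\text{whenever }\xi_j\ne0.\label{Bd}
\end{align}
Then $\psi=\phi\,\cT h$ satisfies $[\psi]\lesssim_{C,\ell}1$ and
\[
\cN_{q,p}(\psi)\gtrsim2^{-dn}\|\wh H\|_p\,(\EE h)^{-1/q}.
\]
\end{lemma}

\begin{proof}
Condition (A) for $r\ge\ell^{-n}$ follows from Lemma \ref{Tlemma}(a) and \eqref{Ad}. For smaller $r$, it follows from $\|\cT h\|_\infty\le C\ell^{n(d-a)}$. By \eqref{Bd}, and \eqref{Ad} with $j=0$, we have $|\wh{\cT h}(\zeta)|\lesssim_C(1+|\zeta|)^{-b/2}$. This gives (B), because $\wh\psi(\xi)=\sum_\zeta\wh{\cT h}(\zeta)\wh\phi(\xi-\zeta)$.

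The average of $k$ over $V^n$ is $((\ell+1)/2\ell)^{dn}\ge2^{-dn}$. Multiplying $H$ by a character translates $\wh H$. Averaging over characters and using Jensen's inequality, we may therefore assume $\|k\wh H\|_p\ge2^{-dn}\|\wh H\|_p$.

Let $f=\cT H/\cT h$, with $f=0$ where $\cT h=0$. Then $|f|\le1$, so $\|f\|_{L^q(\psi)}\le(\EE h)^{1/q}$. Also $\wh{f\psi}(\iota(\xi))=k(\xi)\wh H(\xi)$. Since $f\psi$ is supported in $[-1,1]^d$, its Fourier transform is reproduced by convolution with a fixed Schwartz function. H\"older's inequality then gives $\sum_{\zeta\in\ZZ^d}|\wh{f\psi}(\zeta)|^p\lesssim\int|\wh{f\psi}|^p$.
\end{proof}

\subsection{The Cone}

\begin{lemma}\label{cone}
Let $s\ge1$ and $N\ge2s$ be integers. Put $Q=\ell^{ds}$ and $g=\lfloor N/s\rfloor$, and define $\kappa'$ by $N/s=2+2\kappa'$. Assume $Q\ge g$. There are functions $h^t\ge0$ on $V^N$, indexed by $t\in\FF_Q$, and a function $H$, such that $h=\EE_th^t$ satisfies $|H|\le h$ and the following hold.
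\begin{enumerate}[(a)]
\item Each $h^t$ has mean $1$ and is supported on $Q-1$ points.
\item $\sum_t|\wh{h^t}(\xi)|\le g+2$ for $\xi\ne0$. In particular, $|\wh h(\xi)|\le(g+2)/Q$.
\item $\|h_j\|_\infty\le2\ell^{d(j-2s)_+}$ for $0\le j\le N$.
\item $\|\wh H\|_p^p\ge2^{-p-1}Q^{(P(\kappa')-p)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N/s=g+\sigma$, and identify $V^s$ with $\FF_Q$ as vector spaces over $\FF_\ell$. Cut $\xi\in V^N$ into consecutive blocks of $s$ digits, padding the last block with zeros. This identifies $\xi$ with a polynomial $\xi(t)=c_0+c_1t+\dots+c_gt^g$. Here $c_0,\dots,c_{g-1}$ range over $\FF_Q$, and $c_g$ ranges over an additive subgroup $U$ of size $Q^\sigma$.

Let $\Tr:\FF_Q\to\FF_\ell$ be the trace. For $u\in\FF_Q^\times$ and $t\in\FF_Q$, there is a unique $y(u,t)\in V^N$ with
\[
\xi\cdot y(u,t)=\Tr(u\,\xi(t))\qquad\text{for all }\xi.
\]
The first $2s$ digits of $y(u,t)$ determine $u$ and $ut$, and hence $(u,t)$. With $\chi$ the quadratic character of $\FF_Q^\times$, define
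\[
h^t=\frac{\ell^{dN}}{Q-1}\sum_{u}\one_{\{y(u,t)\}},\qquad H=\frac{\ell^{dN}}{Q(Q-1)}\sum_{u,t}\chi(u)\one_{\{y(u,t)\}}.
\]
Part (a) is clear. We have $\wh{h^t}(\xi)=1$ if $\xi(t)=0$, and $\wh{h^t}(\xi)=-1/(Q-1)$ otherwise. A nonzero $\xi$ has at most $g$ roots, which gives (b). For $j\ge2s$, we have $\|h_j\|_\infty=\ell^{dj}/(Q(Q-1))$. For $j<2s$, $h_j$ is an average of $h_{2s}$. This gives (c).

Suppose $\xi=cw^2$, where $c\ne0$ and $w$ is a monic polynomial. The sum $\sum_u\chi(u)e(-\Tr(ucw(t)^2)/\ell)$ vanishes if $w(t)=0$. Otherwise it is a Gauss sum of modulus $Q^{1/2}$ that does not depend on $t$. Hence $|\wh H(\xi)|\ge\frac12Q^{-1/2}$. It remains to count such $\xi$.

If $g=2m+1$, take $\deg w=m$ and any $c\ne0$. This gives $(Q-1)Q^m$ polynomials, and $P(\kappa')=2m+2$.

If $g=2m$, take either $\deg w=m$ and $c\in U\setminus\{0\}$, or $\deg w=m-1$ and any $c\ne0$. This gives $Q^{m+\sigma}-Q^{m-1}$ polynomials, and $P(\kappa')=2m+2\sigma$.

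In both cases there are at least $\frac12Q^{P(\kappa')/2}$ of them, which gives (d).
\end{proof}

\section{Failure of the Extension Estimate}\label{sec:failure}

From now on $b\le2a$. Call $(q,p)$ \emph{bad} if $\cN_{q,p}(\psi)$ is unbounded as $\psi$ ranges over smooth nonnegative functions supported in $[-1,1]^d$ with $[\psi]\le1$. Since $\cN_{q,p}(c\psi)=c^{1/q'}\cN_{q,p}(\psi)$, the bound $1$ may be replaced by any constant.

\subsection{Three Examples}

\begin{prop}\label{bad}
The pair $(q,p)$ is bad in each of the following cases:
\begin{enumerate}[(i)]
\item $p/q'<1+2\kappa$;
\item $p<P\big((d-\max(a,b))/b\big)$;
\item $a<b<2a$ and $p/q'<1+2\kappa+\Gamma(P(\kappa)-p)$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, constants may depend on $\ell$ but not on $n$. In each case we find, for arbitrarily large $n$, functions $|H|\le h$ on $V^n$ satisfying \eqref{Ad}, \eqref{Bd}, and
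\[
\Lambda:=\|\wh H\|_p^p(\EE h)^{-p/q}\gtrsim\ell^{\eta n},
\]
where $\eta>0$ does not depend on $\ell$. We then fix $\ell$ with $\ell^\eta>2^{dp}$ and apply Lemma \ref{transfer}. Our bounds for $\|h_j\|_\infty$ are log-convex in $j$ on the ranges where they are stated. So \eqref{Ad} need only be checked at the ends of those ranges.

(i) This is the lattice example, as in \cite{HL13,FHR}. Let $\theta=\ell^{-nb/2}$ and $D=\lfloor n(d-a+b/2)/d\rfloor\le n$. Then $\ell^{dD}\approx\theta^{-1-2\kappa}$. Let $H=h$ equal $\theta\ell^{dD}$ where the last $D$ digits vanish, and $0$ elsewhere. Then $\wh h$ equals $\theta$ at $\ell^{dD}$ frequencies and vanishes at the others. This gives \eqref{Bd}. Also $\|h_j\|_\infty=\theta\ell^{d(j-n+D)_+}$, which gives \eqref{Ad}. Finally, $\Lambda\approx\theta^{p/q'-1-2\kappa}$.

(ii) If $a<b$, an example for the exponents $(b,b)$ is also one for $(a,b)$. So assume $b\le a$. For large $s$, let $N=\lfloor(2+2\kappa)s\rfloor$ and $n=\lfloor2ds/b\rfloor\ge N$. Take $h$ and $H$ from Lemma \ref{cone}, as functions of the last $N$ digits of $V^n$. Since $Q\approx\ell^{nb/2}$, Lemma \ref{cone}(b) gives \eqref{Bd}. By Lemma \ref{cone}(c),
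\[
\|h_j\|_\infty\le2\ell^{d(j-n+N-2s)_+}.
\]
At $j=n$ this is $\approx Q^{2\kappa}\approx\ell^{n(d-a)}$, which gives \eqref{Ad}. Since $\kappa'=\kappa+O(1/s)$ and $P$ is Lipschitz, $\Lambda\gtrsim Q^{(P(\kappa)-p)/2}$.

(iii) We insert a block of zero digits into the cone. For large $s$, put $Q=\ell^{ds}$ and
\[
N=\lfloor(2+2\kappa_1)s\rfloor,\qquad n_1=\lfloor2(\kappa_1-\kappa_0)s\rfloor\le s,\qquad\rho=Q^{2(\kappa_1-\kappa_0)/(a-b/2)}.
\]
Let $\theta=\rho^{-b/2}$, $D=\lfloor\log_\ell\rho\rfloor-n_1\ge0$, and $n=N+D$. Then
\[
\theta=Q^{-1/(2\Gamma)},\qquad\ell^{dD}\approx\rho^{d-a+b/2}=\theta^{-1-2\kappa},\qquad\ell^n\approx\rho\,Q^{2/b}.
\]
Let $h^\circ,H^\circ$ be the functions of Lemma \ref{cone}. For $(y',z,y'')\in V^{n_1}\times V^D\times V^{N-n_1}$, define
\[
h(y',z,y'')=\theta\ell^{dD}\one_{\{0\}}(z)\,h^\circ(y',y''),
\]
and define $H$ from $H^\circ$ in the same way.

We have $\wh h(\xi',\zeta,\xi'')=\theta\,\wh{h^\circ}(\xi',\xi'')$. This is always at most $\theta\approx\ell^{-(n_1+D)b/2}$ in modulus. If $\xi''\ne0$, it is $\lesssim\theta/Q\approx\ell^{-nb/2}$. So \eqref{Bd} holds. By Lemma \ref{cone}(c),
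\[
\|h_j\|_\infty\lesssim\begin{cases}\theta\ell^{d(j-n_1)_+}&\text{if }0\le j\le n_1+D,\\ \rho^{d-a}\ell^{d(j-D-2s)_+}&\text{if }n_1+D\le j\le n.\end{cases}
\]
At $j=n_1+D$, both bounds are $\approx\rho^{d-a}$. At $j=n$, the bound is $\approx\rho^{d-a}Q^{2\kappa_1}\lesssim\ell^{n(d-a)}$, because $\kappa_1\le\kappa$. So \eqref{Ad} holds. Finally,
\[
\Lambda\gtrsim\theta^{p/q'}\ell^{dD}Q^{(P(\kappa_1)-p)/2}\approx\theta^{p/q'-1-2\kappa-\Gamma(P(\kappa)-p)}.\qedhere
\]
\end{proof}

\subsection{The Endpoint for Integer \texorpdfstring{$\kappa$}{kappa}}
At this endpoint we cannot afford the factor $2^{-dn}$ in Lemma \ref{transfer}. Instead we add one scale at a time, keeping control of $[\psi]$ with the following lemma.

\begin{lemma}\label{limsup}
Let $\psi_n\to\psi$ weakly, where all these measures are supported in $[-1,1]^d$. Suppose that, for all $x,r,\xi$ and $n$,
\[
\psi_n(B(x,r))\le Cr^d+C_nr^a,\qquad|\wh{\psi_n}(\xi)|\le C(1+|\xi|)^{-d}+C_n(1+|\xi|)^{-b/2}.
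\]
Then $\limsup[\psi_n]\le\max([\psi],\limsup C_n)$.
\end{lemma}

\begin{proof}
For $r\le\epsilon$ and for $|\xi|\ge1/\epsilon$, the hypotheses give (A) and (B) with constant $C_n+o(1)$ as $\epsilon\to0$, uniformly in $n$. On $|\xi|\le1/\epsilon$, we have $\wh{\psi_n}\to\wh\psi$ uniformly. For $r\ge\epsilon$, it suffices to consider a bounded family of balls. If $x_n\to x$ and $r_n\to r>0$, then $\limsup\psi_n(B(x_n,r_n))\le\psi(B(x,r))$. A compactness argument finishes the proof.
\end{proof}

Let $\mathcal D$ be the set of smooth probability densities with compact support in $(-1,1)^d$.

\begin{prop}\label{endpoint}
If $b\le a$, $\kappa\in\NN$, and $p=2+2\kappa$, then $(\infty,p)$ is bad.
\end{prop}

\begin{proof}
We find $C_0,c_0>0$ with the following property. If $\psi\in\mathcal D$ and $C_1>\max([\psi],C_0)$, then some $\psi'\in\mathcal D$ satisfies
\[
[\psi']<C_1\qquad\text{and}\qquad\|\wh{\psi'}\|_p^p\ge\|\wh\psi\|_p^p+c_0 .
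\]
Iterating this, and taking $f=1$ in (R), proves the proposition. Implicit constants below depend only on $a,b,d$ and $\phi$.

\textit{Step 1: Construction.} Fix a small $\rho>0$, and let $\ell\to\infty$. Apply Lemma \ref{cone} with $s=1$ and $N=p$, so that $Q=\ell^d$. Put $R=Q^{2/b}$ and $L=\rho^{-1}R^{(a-b)/d}$. Then $\rho L\ge1$ and $L\ell^N=R/\rho$, and $L\le R$ for large $\ell$. Choose points $x_t\in\supp\psi$, $t\in\FF_Q$, whose empirical measures converge weakly to $\psi$. Define
\[
g_t(x)=\phi_\rho(x-x_t)\,\cT h^t(Lx),\qquad\psi_\ell=\phi_{1/R}*\EE_tg_t .
\]

\textit{Step 2: Fourier decay.} Separate the constant term of each $\cT h^t$. This gives $\wh{\psi_\ell}=M_\ell+D_\ell$, where
\[
M_\ell(\xi)=\wh\phi(\xi/R)\,\wh\phi(\rho\xi)\,\EE_te(-x_t\cdot\xi).
\]
By Lemma \ref{cone}(b),
\[
|D_\ell(\xi)|\lesssim Q^{-1}|\wh\phi(\xi/R)|\sum_{\zeta\in\ZZ^d}|\wh\phi(\rho\xi-\rho L\zeta)| .
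\]
The last sum is $\lesssim1$. It is $L\ZZ^d$-periodic, with mean $\lesssim(\rho L)^{-d}=R^{b-a}$. Therefore
\begin{equation}\label{Dell}
|D_\ell(\xi)|\lesssim Q^{-1}|\wh\phi(\xi/R)|\lesssim(1+|\xi|)^{-b/2},\qquad\|D_\ell\|_1\lesssim Q^{-1}R^{d-a+b}=Q^{1+2\kappa}.
\end{equation}
Thus $D_\ell\to0$ uniformly. Also $|M_\ell|\le|\wh\phi(\rho\,\cdot)|$, and $M_\ell\to\wh{\psi*\phi_\rho}$ pointwise and in $L^p$. In particular, $\psi_\ell\to\psi*\phi_\rho$ weakly.

\textit{Step 3: Regularity.} We have $\EE_tg_t(x)\lesssim\rho^{-d}\cT h(Lx)$. By Lemma \ref{Tlemma}(a) with $j=2$ and Lemma \ref{cone}(c),
\[
\int_{B(x,r)}\EE_tg_t\lesssim\rho^{-d}(r^d+L^{-d}Q^{-2})=\rho^{-d}r^d+R^{-a}.
\]
The same bound holds for $\psi_\ell$, and also $\|\psi_\ell\|_\infty\lesssim\rho^{-d}+R^{d-a}$. Hence $\psi_\ell(B(x,r))\lesssim\rho^{-d}r^d+r^a$ for all $r$. Since $[\psi*\phi_\rho]\le[\psi]$, Lemma \ref{limsup} gives $\limsup[\psi_\ell]\le\max([\psi],C_0)$, with $C_0$ independent of $\psi$ and $\rho$.

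\textit{Step 4: Lower bound.} By Lemma \ref{Tlemma}(b) and Lemma \ref{cone}(a), each $g_t$ gives mass $\gtrsim1$ to a union of $\lesssim Q(\rho L)^d$ cubes of side $\rho/R$. So $\psi_\ell$ gives mass $\gtrsim1$ to a set of measure $\lesssim Q^2(\rho L)^dR^{-d}=Q^{-2\kappa}$. By Cauchy-Schwarz and Plancherel, $\|D_\ell\|_2^2\gtrsim Q^{2\kappa}$ for large $\ell$. H\"older's inequality and \eqref{Dell} now give
\[
\|D_\ell\|_p^p\ge\|D_\ell\|_2^{2(p-1)}\|D_\ell\|_1^{-(p-2)}\gtrsim1 .
\]
Since $D_\ell\to0$ uniformly and $M_\ell$ converges in $L^p$, there is a constant $c_0>0$ such that
\[
\liminf\|\wh{\psi_\ell}\|_p^p\ge\|\wh{\psi*\phi_\rho}\|_p^p+2c_0 .
\]
Take $\rho$ small, then $\ell$ large, and let $\psi'=\psi_\ell/\int\psi_\ell$.
\end{proof}

\section{Construction of \texorpdfstring{$\mu$}{mu}}\label{sec:measure}

We alternate between inserting a bad density and shrinking the support.

\subsection{Shrinking the Support}

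\begin{lemma}\label{thin}
Let $\psi\in\mathcal D$ and $\max(a,b)<\sigma<d$. For large $n$ there are $\psi_n\in\mathcal D$ such that $\psi_n\to\psi$ weakly and $\limsup[\psi_n]\le[\psi]$. Each $\psi_n$ is supported in $n$ cubes of side $2n^{-1/\sigma}$ with centers in $\supp\psi$.
\end{lemma}

\begin{proof}
Here constants may depend on $\psi$ and $\sigma$. Let $r=n^{-1/\sigma}$, and let $\nu_n$ be the empirical measure of $n$ independent points with law $\psi$. With probability tending to $1$,
\begin{align*}
|\wh{\nu_n}(\xi)-\wh\psi(\xi)|&\lesssim n^{-1/2}\log n&&\text{for }|\xi|\le r^{-2},\\
\nu_n(I)&\le2\psi(I)+n^{-1}\log^2n&&\text{for dyadic }I\text{ with }r/2\le\side(I)\le1.
\end{align*}
The first bound follows from Hoeffding's inequality on a $1/n$-net, since both transforms are Lipschitz. The second follows from Chernoff's inequality. In each case there are $n^{O(1)}$ exceptional events, each of probability $\lesssim e^{-c\log^2n}$.

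Fix such a $\nu_n$, and put $\psi_n=\nu_n*\phi_r$. Then $\psi_n\to\psi$ weakly. For $|\xi|\ge r^{-2}$, we have $|\wh\phi(r\xi)|\lesssim(1+|\xi|)^{-d}$. So for all $\xi$ and all radii $\rho$,
\begin{align*}
|\wh{\psi_n}(\xi)|&\lesssim(1+|\xi|)^{-d}+r^{\sigma/2}|\wh\phi(r\xi)|\log n,\\
\psi_n(B(x,\rho))&\lesssim\rho^d+\min(1,\rho/r)^d\,r^\sigma\log^2n .
\end{align*}
Since $\sigma>\max(a,b)$, Lemma \ref{limsup} applies with $C_n\to0$.
\end{proof}

\subsection{Passing to the Limit}

\begin{prop}\label{glue}
Given countably many bad pairs, there is a probability measure $\mu$ that satisfies (A) and (B) and fails (R) at each of these pairs. Its support is compact and has Hausdorff dimension $\max(a,b)$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the compact metrizable space of probability measures on $[-1,1]^d$, with the weak topology. We need two properties of $\cN_{q,p}$.

First, it is lower semicontinuous on $\mathcal M$. Indeed, it is the supremum of $\|\wh{f\mu}\|_{L^p(B(0,R))}/\|f\|_{L^q(\mu)}$ over $R$ and continuous $f$. When $q=\infty$, we use the supremum norm in the denominator.

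Second, $\cN_{q,p}(\nu)\le\cN_{q,p}(\mu)$ if $\nu\le\mu$. To see this, write $f\nu=fg\mu$ with $0\le g\le1$, and note that $\|fg\|_{L^q(\mu)}\le\|f\|_{L^q(\nu)}$.

List the pairs as $(q_j,p_j)$, with each appearing infinitely often. Choose $\sigma_j<d$ decreasing to $\max(a,b)$. Start with any $\psi_0\in\mathcal D$ and $C_1>[\psi_0]$, and with $U_0=(-1,1)^d$ and $\mathcal O_0=\mathcal M$.

Suppose we have open sets $U_{j-1}\subseteq U_0$ and $\mathcal O_{j-1}\subseteq\mathcal M$, and a density $\psi_{j-1}\in\mathcal D\cap\mathcal O_{j-1}$ supported in $U_{j-1}$ with $[\psi_{j-1}]<C_1$. Rescale the densities in the definition of a bad pair into a fixed closed cube in $U_{j-1}$. This gives smooth $\beta\ge0$ with $[\beta]$ bounded and $\cN_{q_j,p_j}(\beta)$ arbitrarily large. Put
\[
\psi'=\frac{\psi_{j-1}+c\beta}{1+c\int\beta}.
\]
Choose $c>0$ so small that $\psi'\in\mathcal O_{j-1}$ and $[\psi']<C_1$ for all these $\beta$. Then choose $\beta$ so that $\cN_{q_j,p_j}(\psi')>j$. Choose an open set $\mathcal O_j\ni\psi'$ whose closure lies in $\mathcal O_{j-1}\cap\{\cN_{q_j,p_j}>j\}$.

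Now apply Lemma \ref{thin} to $\psi'$, with $\sigma=\sigma_j$ and a large $n_j\ge j$. We obtain $\psi_j\in\mathcal D\cap\mathcal O_j$ with $[\psi_j]<C_1$. Its support lies in a union $U_j$ of $n_j$ open cubes of side $3n_j^{-1/\sigma_j}$, with $\overline{U_j}\subseteq U_{j-1}$.

Let $\mu$ be a weak limit point of $(\psi_j)$. Then $[\mu]\le C_1$. Also $\mu\in\overline{\mathcal O_j}$ for every $j$, so (R) fails at each of the given pairs. Since $\supp\mu\subseteq\overline{U_j}$ for every $j$, its dimension is at most $\max(a,b)$. The reverse inequality follows from (A) and (B); see \cite[Chapters 2 and 3]{Mat}.
\end{proof}

\subsection{Completing the Proofs of Theorems \ref{main} and \ref{nongeo}}
The positive statements are Propositions \ref{positive} and \ref{positive2}.

For the negative statements, apply Proposition \ref{glue} to all pairs in Proposition \ref{bad} with $p$ rational and $q$ rational or infinite. If $b\le a$ and $\kappa\in\NN$, include the pair $(\infty,2+2\kappa)$ from Proposition \ref{endpoint}. Let $\mu$ be the resulting measure.

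Since $\mu$ is finite, (R) at $(q,p)$ implies (R) at every $(\tilde q,\tilde p)$ with $\tilde q\ge q$ and $\tilde p\ge p$. The inequalities in Proposition \ref{bad} are strict. So every pair outside \eqref{range} when $b\le a$, or outside \eqref{range2} when $b>a$, lies below a chosen pair in this sense. Hence (R) fails there. If $b\ge a$, the support of $\mu$ has dimension $b$, so it is a Salem set by (B). \qed

\section{Glossary of Fixed Notation}\label{sec:glossary}
\begin{itemize}
\item $\kappa=(d-a)/b$, $p_*=2+4\kappa$, and $P(x)=2+2x+2\dist(x,\ZZ)$ (Section 1.1).
\item $\kappa_0,\kappa_1,\Gamma$: the parameters used when $b>a$ (Section 1.2).
\item $[\mu]$, $\cN_{q,p}(\mu)$: the best constants in (A)--(B) and in (R) (Section 1.3).
\item $E$, $\Phi_R$: the extension operator and a Gaussian (Section \ref{sec:weighted}).
\item $\ell$, $V$, $\cT$, $\phi$: an odd prime, the digit space $\FF_\ell^d$, the operator \eqref{T}, and a bump function (Section \ref{sec:finite}).
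\item $\mathcal D$: smooth probability densities supported in $(-1,1)^d$ (Section \ref{sec:failure}).
\end{itemize}

\end{document}
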